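\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\dsing}{\delta_{\mathrm{sing}}}
\newcommand{\di}{\partial_{\mathrm i}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\RE}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\numberwithin{equation}{section}

\title[Poincar\'e series in Hilbert geometry]{Meromorphic continuation of Poincar\'e series in Hilbert geometry}
\author{Claude}
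\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a discrete group acting convex cocompactly on a properly convex domain, which need not be strictly convex. We show that its Poincar\'e series, and the Dirichlet series counting closed geodesics by Hilbert length, extend meromorphically to the half-plane $\RE s>\dsing$. Here $\dsing$ is the growth rate of the elements whose first singular value gap stays bounded.

For rank-one groups this half-plane reaches strictly beyond the critical exponent. For groups hyperbolic relative to virtually abelian subgroups, and so for all closed rank-one convex projective $3$-manifolds, it contains $\RE s>0$. In that setting, a flat of irrational slope makes the imaginary axis a natural boundary for the distribution-valued series.
\end{abstract}

\maketitle

On a closed hyperbolic surface, the Dirichlet series which count orbit points and closed geodesics extend meromorphically to the complex plane, by work of Selberg and Huber. The first pole gives the leading term of the counting functions, and the other poles are the resonances. Ruelle \cite{Ru76} used transfer operators to study such series without harmonic analysis. Continuation is now known for the zeta functions of smooth Anosov and Axiom A flows \cite{GLP,DZ,DG}, and for Poincar\'e series in negative curvature \cite{DR}.

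Blayac and Zhu \cite{BZ} obtained the leading-order counting results of Margulis and Roblin for rank-one convex projective manifolds. A large part of the interest of their setting is that the universal cover need not be strictly convex. It may then contain flats, the fundamental group need not be word-hyperbolic, and the geodesic flow is neither smooth nor uniformly hyperbolic. The continuation theorems above do not apply to such manifolds.

In this paper we continue the counting series past the critical exponent in this setting, and we locate the place where the flats intervene. We use no symbolic coding, and the main theorem needs no hyperbolicity assumption on the group.

\subsection*{Main results}

Let $V=\R^{n+1}$ with its Euclidean norm. Let $\Omega\subset\mathbf P(V)$ be a properly convex domain, $d$ its Hilbert metric, $C\subset V$ an open convex cone over it, and $C^*$ the open dual cone. We identify an element of $\Aut(\Omega)$ with its lift of determinant $\pm1$ preserving $C$.

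{\bf Throughout, $\Gamma\le\Aut(\Omega)$ is an infinite discrete subgroup which acts cocompactly on a non-empty closed convex set $\Cc\subset\Omega$.} This covers the groups dividing $\Omega$, and the convex cocompact groups of \cite{DGK}.

Fix $o\in C$ over a point of $\Cc$, and $o^*\in C^*$ with $o^*(o)=1$. Put $|\gamma|=d(o,\gamma o)$, and $N(A)=o^*(Ao)$ for $A\in\End(V)$. The set
\[
\mathcal K=\{A\in\End(V) \mid A\overline C\subset\overline C,\ N(A)=1\}
\]
is a convex body in the hyperplane $\{N=1\}$. Let $X=\mathcal K\times\mathcal K$, and set
\[
x_\gamma=\Big(\frac{\gamma}{N(\gamma)},\frac{\gamma^{-1}}{N(\gamma^{-1})}\Big)\in X,
\qquad
w_s(\gamma)=\big(N(\gamma)N(\gamma^{-1})\big)^{-s/2}.
\]
For real $s$, the weight $w_s(\gamma)$ is comparable to $e^{-s|\gamma|}$. For an ellipsoid, with $o^*$ polar to $o$, it equals $(\cosh|\gamma|)^{-s}$. Our main object is the {\bf orbit distribution}
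\[
\Pc_s(F)=\sum_{\gamma\in\Gamma}w_s(\gamma)F(x_\gamma),\qquad F\in C^\infty(X).
\]
This series converges when $\RE s$ exceeds the critical exponent $\delta$ of $\Gamma$.

For $E\subset\Gamma$, write $\delta(E)$ for the abscissa of convergence of $\sum_{\gamma\in E}e^{-s|\gamma|}$, which is $-\infty$ if $E$ is finite. Let $\sigma_1\ge\sigma_2\ge\cdots$ denote singular values, and let $\alpha=\log(\sigma_1/\sigma_2)$. The {\bf singular exponent} of $\Gamma$ is
\[
\dsing=\sup_{R>0}\delta(\Gamma_R),\qquad\text{where }\Gamma_R=\{\gamma\in\Gamma\mid\alpha(\gamma)\le R\}.
\]
Finally, let $X_1\subset X$ be the compact set of pairs of matrices of rank one.

\begin{introthm}\label{thm:A}
The orbit distribution has the following properties.
\begin{enumerate}[(i)]
\item It extends meromorphically to $\RE s>\dsing$. Precisely, for each real $\sigma>\dsing$ there is $r$ such that $s\mapsto\Pc_s$ extends to a meromorphic function from $\{\RE s>\sigma\}$ to the dual of $C^r(X)$.
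\item Its polar parts in this half-plane are supported on $X_1$.
\item If $\dsing>-\infty$, there is $F\in C^\infty(X)$, vanishing near $X_1$, such that $\Pc_s(F)$ is singular at $s=\dsing$.
\end{enumerate}
\end{introthm}

Thus no larger half-plane satisfies (i) and (ii). We call the poles of $\Pc_s$ the {\bf resonances} of $\Gamma$.

Suppose that $\Gamma$ is torsion-free, and let $M=\Omega/\Gamma$. Let $\Gc$ be the set of oriented primitive closed geodesics of $M$ which are covered by axes of biproximal elements, and let $\ell(c)$ be the Hilbert length of $c\in\Gc$. When $\Gamma$ divides $\Omega$, these are exactly the rank-one closed geodesics counted in \cite{BZ}, by \cite[Prop.\,6.8]{Is}.

\begin{introcor}\label{cor:B}
The following series extend meromorphically to $\RE s>\dsing$, with poles only at resonances.
\begin{enumerate}[(i)]
\item (Orbit points) For $v,v'\in C$, $\xi,\xi'\in C^*$ and $\varphi\in C^\infty(\overline\Omega\times\overline\Omega)$,
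\[
\sum_{\gamma\in\Gamma}\varphi(\gamma v,\gamma^{-1}v')\,\big(\xi(\gamma v)\,\xi'(\gamma^{-1}v')\big)^{-s/2}.
\]
The same holds for $\sum_\gamma(\|\gamma\|_2\|\gamma^{-1}\|_2)^{-s/2}$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
\item (Closed geodesics) For $\Gamma$ torsion-free and $f\in C^\infty(M)$,
\[
\eta_f(s)=\sum_{c\in\Gc}\sum_{m\ge1}e^{-sm\ell(c)}\int_c f .
\]
\end{enumerate}
\end{introcor}

For $f=1$ we have $\eta_f=-\zeta'/\zeta$, where $\zeta(s)=\prod_{c\in\Gc}(1-e^{-s\ell(c)})^{-1}$ is the Ruelle zeta function. The next result shows how far these continuations go.

\begin{introthm}\label{thm:C}
The singular exponent satisfies the following.
\begin{enumerate}[(i)]
\item If $\Gamma$ is convex cocompact and non-elementary rank-one, then $\dsing<\delta$.
\item If $\Gamma$ is convex cocompact and hyperbolic relative to infinite subgroups $P_1,\dots,P_m$, then $\dsing\le\max_j\delta(P_j)$. In particular $\dsing\le0$ if the $P_j$ are virtually abelian.
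\item If $\Omega$ is strictly convex, then $\dsing=-\infty$. The converse holds if $\Gamma$ divides $\Omega$.
\end{enumerate}
\end{introthm}

The group of a closed non-elementary rank-one convex projective $3$-manifold is hyperbolic relative to a possibly empty family of virtually abelian subgroups \cite{Be,IZ2}. So for every such manifold the series of Corollary~\ref{cor:B} extend to $\RE s>0$. Part (ii) also applies to the examples of \cite{BV}, whose peripheral subgroups are not virtually abelian. For higher-rank symmetric domains $\dsing$ can equal $\delta$, and then Theorem~\ref{thm:A} gives no continuation.

\begin{introthm}\label{thm:D}
Let $\Gamma$ be convex cocompact and hyperbolic relative to virtually abelian subgroups. Suppose that one of them, $P$, is isomorphic to $\Z^2$ and fixes the vertices $e_0,e_1,e_2$ of a properly embedded triangle of $\Omega$. Suppose that no non-trivial element of $P$ has the same eigenvalue on $e_0$ and on $e_1$.

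Then $\dsing=0$, and $\Pc_s$ has no meromorphic extension, with values in the dual of any $C^r(X)$, across any point of the imaginary axis.
\end{introthm}

To prove Theorem~\ref{thm:A}, we follow the segment $[o,\gamma o]$ and stop at the first nearby orbit point $ko$ for which $k$ has a large singular value gap. The decision to stop is taken with a smooth cutoff. The resulting partition of unity need not come from a Markov partition. Because the sum runs over the whole group, it still gives an exact equation for $\Pc_s$. Stopping at both ends of the segment produces uniform contractions of $X$. All the time spent near flats is absorbed in the set of possible first steps $k$, whose exponent is at most $\dsing$.

\subsection*{Zeta functions and Poincar\'e series in higher rank}

The closest earlier results concern Anosov groups, for which $\dsing=-\infty$. Pollicott and Sharp \cite{PS} continued the Ruelle zeta function of projective Anosov surface groups to the plane. Delarue, Monclair and Sanders \cite{DMS1,DMS2} did so for all torsion-free Anosov groups, by constructing analytic Axiom A flows. Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW} developed a theory of resonances for these groups. What is new here is the case where $\Gamma$ is not Anosov.

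Several ingredients have well-known sources. Describing a group action by locally expanding elements goes back to Sullivan \cite{Su}. The bound on the essential spectrum in $C^r$ follows Ruelle \cite{Ru90}. The relation between singular value gaps and boundary faces is studied in \cite{IW}. Theorem~\ref{thm:C}(i) is a growth gap of the kind proved by Yang \cite{Ya}. Contraction at each change of peripheral coset, used for Theorem~\ref{thm:C}(ii), also appears in Weisman's work \cite{We}. The series which obstructs continuation in Theorem~\ref{thm:D} is of a type studied by Hecke \cite{Hec}.

Our results have the following limits. We do not prove that the poles of $\zeta'/\zeta$ are simple with integer residues, so we do not obtain a single-valued continuation of $\zeta$ itself. We prove no bounds in vertical strips, and hence no error terms for counting functions. The lengths in Corollary~\ref{cor:B}(ii) are exact Hilbert lengths, but in (i) the Hilbert distance is replaced by a smooth quantity within bounded distance of it. Finally, Theorem~\ref{thm:D} concerns the distribution, and not each individual series of Corollary~\ref{cor:B}.

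\subsection*{Organization}

Section~\ref{sec:hg} contains the estimates from Hilbert geometry that we need. Section~\ref{sec:sing} proves parts (i) and (iii) of Theorem~\ref{thm:C}. Section~\ref{sec:cont} proves Theorem~\ref{thm:A} and Corollary~\ref{cor:B}(i), and Section~\ref{sec:geod} proves Corollary~\ref{cor:B}(ii). Section~\ref{sec:rel} treats relatively hyperbolic groups, and proves Theorems~\ref{thm:C}(ii) and~\ref{thm:D}.

\section{Hilbert geometry}\label{sec:hg}

\subsection{Cones and norms}

We identify $\overline\Omega$ with $\overline C\cap\{o^*=1\}$. When a vector of $\overline C\smallsetminus\{0\}$ is used as a point of $\overline\Omega$, it is rescaled accordingly. Write $x\le y$ if $y-x\in\overline C$. For non-zero $x,y\in\overline C$, let
\[
d(x,y)=\inf\{r\ge0\mid e^{-r}x\le\lambda y\le e^rx\text{ for some }\lambda>0\}.
\]
This is finite exactly when $x$ and $y$ lie in the same open face of $\overline\Omega$, and it is the Hilbert metric of that face. Linear maps preserving $\overline C$ do not increase it. The inequalities $e^{-r}x\le x'\le e^rx$ persist when we add a positive multiple of $y$ to both $x$ and $x'$. Hence, for $x,x'\in\Omega$ and $y\in\overline\Omega$,
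\begin{equation}\label{eq:fellow}
\text{every point of $[x,y]\cap\Omega$ is within distance $d(x,x')$ of $[x',y]$.}
\end{equation}

The unit ball of $V$ lies in an order interval $\{-to\le v\le to\}$. So the operator norm satisfies $\|A\|\asymp N(A)$ for all $A$ with $A\overline C\subset\overline C$. In particular $\mathcal K$ is compact. It has $o\otimes o^*$ as an interior point. The least $t$ with $\gamma o\le to$ is comparable to $N(\gamma)$, and the least $t$ with $o\le t\gamma o$ is comparable to $N(\gamma^{-1})$. Therefore
\begin{equation}\label{eq:length}
N(\gamma)N(\gamma^{-1})\asymp e^{2|\gamma|}.
\end{equation}

We have $e^{-\alpha(g)}=\|\Lambda^2g\|/\|g\|^2$. Multiplying $g$ on either side by an element of a fixed finite set changes $\alpha(g)$ by a bounded amount. We put
\[
\gap(\gamma)=\min\{\alpha(\gamma),\alpha(\gamma^{-1})\}.
\]
The set $\{\gap\le R\}$ equals $\Gamma_R\cup\Gamma_R^{-1}$, so its exponent is at most $\dsing$.

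We fix $\rho>0$ such that every point of $\Cc$ is within distance $\rho$ of $\Gamma o$.

\subsection{Aligned products}

\begin{lem}\label{lem:align}
For each $r>0$ there is $c(r)>0$ with the following property. If $g\in\Gamma$, $q\in\overline\Omega$, and $[g^{-1}o,q]$ meets the closed ball $\overline B(o,r)$, then $o^*(gq)\ge c(r)N(g)$.
\end{lem}

\begin{proof}
There is $\epsilon>0$ such that $z\ge\epsilon o$ for all $z\in\overline B(o,r)$. Choose such a $z$ which is a convex combination of $g^{-1}o/N(g^{-1})$ and $q$. Applying $o^*\circ g$ gives
\[
\epsilon N(g)\le N(g^{-1})^{-1}+o^*(gq).
\]
So $o^*(gq)\ge\epsilon N(g)/2$ whenever $N(g)N(g^{-1})\ge2/\epsilon$. By \eqref{eq:length}, only finitely many $g$ remain. For each of them $o^*\circ g$ has a positive minimum on $\overline\Omega$.
\end{proof}

\begin{lem}\label{lem:product}
Let $k,h\in\Gamma$, and suppose that $ko$ is within distance $r$ of $[o,kho]$. Then
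\[
N(kh)\ge c(r)N(k)N(h),\qquad N(h^{-1}k^{-1})\ge c(r)N(h^{-1})N(k^{-1}).
\]
Moreover $\alpha(kh)\ge\alpha(k)+\alpha(h)-C(r)$, for a constant $C(r)$.
\end{lem}

\begin{proof}
The segment $[k^{-1}o,ho]$ meets $\overline B(o,r)$. Apply Lemma~\ref{lem:align} to $g=k$ and $q=ho$, and then to $g=h^{-1}$ and $q=k^{-1}o$. The last assertion follows from the first and from $\|\Lambda^2(kh)\|\le\|\Lambda^2k\|\,\|\Lambda^2h\|$.
\end{proof}

\subsection{Projective maps and their limits}

\begin{lem}\label{lem:proj}
Let $W$ be a Euclidean space, $\lambda\in W^*$, and $Q\subset\{\lambda=1\}$ a compact set. Fix $c>0$. Let $L\in\mathrm{GL}(W)$ and $w\in Q$ satisfy $\lambda(Lw)\ge c\|L\|$, and put $\Phi(v)=Lv/\lambda(Lv)$.

Then the derivatives of $\Phi$ at $w$ of any given order are bounded independently of $L$ and $w$. Moreover $\|D\Phi(w)\|\le C'e^{-\alpha(L)}$, with $C'$ independent of $L$ and $w$.
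\end{lem}

\begin{proof}
We may assume $\|L\|=1$, and then the first assertion is clear. The vector $D\Phi(w)u$ is the contraction of $Lw\wedge Lu$ with $\lambda$, divided by $\lambda(Lw)^2$. This gives the second assertion.
\end{proof}

\begin{lem}\label{lem:limits}
Suppose that $|\gamma_i|\to\infty$ and $x_{\gamma_i}\to(A,B)$. Then $AB=BA=0$, the kernels of $A$ and $B$ miss $C$, and $Ay=\lim\gamma_iy\in\partial\Omega$ for every $y\in\Omega$.

If $\alpha(\gamma_i)$ is bounded, then $\rank A\ge2$, and $A(\Omega)$ is a relatively open convex set of positive dimension. In particular $Ao$ is then not extremal.
\end{lem}

\begin{proof}
The products vanish by \eqref{eq:length}. The form $o^*\circ A$ is non-negative on $C$ and non-zero, so it is positive on $C$. The same holds for $B$. Thus $\gamma_iy\to Ay$, and this limit lies in $\partial\Omega$ because the action is proper. The last assertions hold because singular values are continuous and a linear map is open onto its image.
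\end{proof}

\section{The singular exponent}\label{sec:sing}

Put $C_0=C(2\rho)$, which we take to be positive, and $R_0=2C_0+1$. Let
\[
a(T)=\#\{k\in\Gamma_{R_0}\mid |k|\le T+2\rho\}.
\]

\begin{lem}\label{lem:attained}
We have $\dsing=\delta(\Gamma_{R_0})$, and $\dsing\le\frac1T\log a(T)$ for every $T>0$.
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma_R$. Divide $[o,\gamma o]$ into $m$ equal parts by points $z_0,\dots,z_m$. Choose $\gamma_i\in\Gamma$ with $d(\gamma_io,z_i)\le\rho$, with $\gamma_0=1$ and $\gamma_m=\gamma$. Set $k_i=\gamma_{i-1}^{-1}\gamma_i$.

For $i<j$, the point $\gamma_io$ is within $2\rho$ of $[o,\gamma_jo]$, by \eqref{eq:fellow}. So Lemma~\ref{lem:product} gives
\[
\alpha(\gamma_j)\ge\alpha(\gamma_i)+\alpha(\gamma_i^{-1}\gamma_j)-C_0\ge\alpha(\gamma_i)-C_0 .
\]
It follows that if $i<j$ and $\alpha(k_j)>R_0$, then $\alpha(\gamma_j)\ge\alpha(\gamma_i)+1$. Hence at most $R+C_0$ of the $k_i$ lie outside $\Gamma_{R_0}$.

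If $|\gamma|\le mT$, then $|k_i|\le T+2\rho$ for all $i$. For fixed $R$ and $T$, the number of such $\gamma\in\Gamma_R$ is therefore $O(m^{R+C_0}a(T)^m)$. Thus $\delta(\Gamma_R)\le\frac1T\log a(T)$. If $\Gamma_{R_0}$ is infinite, we conclude by letting $T\to\infty$.

If $\Gamma_{R_0}$ is finite, there is $L$ such that parts of length at least $L$ give $k_i\notin\Gamma_{R_0}$. Then $[o,\gamma o]$ cannot be divided into more than $R+C_0$ such parts. So every $\Gamma_R$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(i)]
The Sullivan measure of $\Gamma$ is finite \cite[\S7.1]{Bl}. By \cite[Th.\,A(i)]{BZ}, the measures $e^{-\delta t}\sum_{|\gamma|\le t}\mathcal D_{\gamma o}$, where $\mathcal D_x$ is the Dirac mass at $x$, converge weakly on $\overline\Omega$ to a multiple of the Patterson--Sullivan measure. By \cite[Th.\,1.6]{Bl}, this measure is carried by extremal points of $\partial\Omega$.

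By Lemma~\ref{lem:limits}, the closure of $\Gamma_{R_0}o$ contains no such point. So $a(T)=o(e^{\delta T})$. Apply Lemma~\ref{lem:attained} with any $T$ for which $a(T)<e^{\delta T}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(iii)]
If some $\Gamma_R$ is infinite, Lemma~\ref{lem:limits} gives a non-extremal point of $\partial\Omega$.

Conversely, let $\Gamma$ divide $\Omega$, and let $x\in\partial\Omega$ be non-extremal. Choose $\gamma_i$ such that $\gamma_io$ stays at bounded distance from points of $[o,x)$ tending to $x$. By \cite[Prop.\,5.7]{IZ1}, any limit of $\gamma_i/N(\gamma_i)$ maps $\Omega$ onto the open face of $x$. So every such limit has rank at least two, and $\alpha(\gamma_i)$ is bounded.
\end{proof}

\section{Continuation of the orbit distribution}\label{sec:cont}

\subsection{A smooth stopping rule}

The pairs $(p,q)\in\overline\Omega\times\overline\Omega$ for which $[p,q]$ meets $\overline B(o,\rho)$ form a compact set. Those for which $[p,q]$ meets the open ball $B(o,\rho+1)$ form a relatively open set. Choose a smooth function $b\colon\overline\Omega\times\overline\Omega\to[0,1]$ which equals $1$ on the first set and is supported in the second. For $k\in\Gamma$ and $y\in\overline\Omega$, put
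\[
b_k(y)=b(k^{-1}o,k^{-1}y).
\]
Thus $b_k(y)=1$ if $ko$ is within $\rho$ of $[o,y]$, and $b_k$ vanishes near $y$ unless $ko$ is within $\rho+1$ of $[o,y]$.

Let $R$ be a large number, to be fixed in \S\ref{sub:spectrum}, and let $G=\{k\in\Gamma\mid\gap(k)\ge R\}$. Choose a total order $\prec$ on $G$ such that $j\prec k$ whenever $|j|<|k|$. For $k\in G$, define
\[
\chi_k(y)=b_k(y)\prod_{j\in G,\ j\prec k}(1-b_j(y)).
\]
For $\gamma\in\Gamma$, only finitely many $b_k(\gamma o)$ are non-zero, and
\begin{equation}\label{eq:partition}
1=e(\gamma)+\sum_{k\in G}\chi_k(\gamma o),\qquad\text{where } e(\gamma)=\prod_{k\in G}(1-b_k(\gamma o)).
\end{equation}
Since $b_\gamma(\gamma o)=1$, we have $e(\gamma)=0$ for $\gamma\in G$. Let $S$ be the set of $k\in G$ such that $\chi_k(\gamma o)\ne0$ for some $\gamma\in\Gamma$.

\begin{lem}\label{lem:S}
The function $\gap$ is bounded on $S$. In particular $\delta(S)\le\dsing$.
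\end{lem}

\begin{proof}
Suppose that $\chi_k(\gamma o)\ne0$, and choose $z\in[o,\gamma o]$ within $\rho+1$ of $ko$. If $d(o,z)<2\rho+2$, then $k$ lies in a fixed finite set.

Otherwise, let $z'\in[o,z]$ be at distance $2\rho+2$ from $z$. Since $z'\in\Cc$, there is $j\in\Gamma$ with $d(jo,z')\le\rho$. Then $b_j(\gamma o)=1$ and $|j|\le|k|-1$. As $\chi_k(\gamma o)\neq0$, this forces $j\notin G$, that is, $\gap(j)<R$. Finally $|j^{-1}k|\le4\rho+3$, so $\gap(k)-\gap(j)$ is bounded.
\end{proof}

The next lemma is the reason for stopping at the \emph{first} admissible point. Only the earlier points enter $\chi_k$, and seen from $ko$ their cutoffs have bounded derivatives.

\begin{lem}\label{lem:cutoff}
For each $r$ there is $C_r$ such that, for every $k\in G$, the function $q\mapsto\chi_k(kq)$ on $\overline\Omega$ has $C^r$ norm at most $C_r(1+|k|)^r$.
\end{lem}

\begin{proof}
Put $\rho'=\rho+1$. The function is
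\[
q\longmapsto b(k^{-1}o,q)\prod_{j\prec k}\big(1-b(j^{-1}o,j^{-1}kq)\big).
\]
Fix $q$ in the support of the first factor, and let $y=kq$. There is $z_k\in[o,y]$ within $\rho'$ of $ko$.

The factor indexed by $j$ equals $1$ near $q$, unless there is $z_j\in[o,y]$ within $\rho'$ of $jo$. In that case $d(o,z_j)\le|k|+\rho'$. The number of $j\in\Gamma$ with $jo$ in a ball of radius $\rho'+1$ is bounded independently of the centre. So there are $O(1+|k|)$ such indices $j$.

For each of them, we claim that $ko$ is within $4\rho'$ of $[jo,y]$. If $z_k\in[z_j,y]$, this follows from \eqref{eq:fellow}. Otherwise
\[
d(z_k,z_j)=d(o,z_j)-d(o,z_k)\le|j|-|k|+2\rho'\le2\rho',
\]
so $d(jo,ko)\le4\rho'$. This proves the claim.

Set $g=j^{-1}k$. The claim says that $[g^{-1}o,q]$ meets $\overline B(o,4\rho')$. By Lemmas~\ref{lem:align} and~\ref{lem:proj}, the projective map $g$ has uniformly bounded derivatives at $q$. Thus each of the $O(1+|k|)$ non-trivial factors takes values in $[0,1]$ and has uniformly bounded derivatives at $q$. The Leibniz rule gives the result.
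\end{proof}

\subsection{The functional equation}

For a non-zero matrix $A$ preserving $\overline C$, write $[A]=A/N(A)\in\mathcal K$. Define diffeomorphisms of $X$ by
\[
\phi_k(A,B)=([kA],[Bk^{-1}]),\qquad\iota(A,B)=(B,A).
\]
They satisfy $\phi_k(x_h)=x_{kh}$ and $\iota(x_h)=x_{h^{-1}}$.

Let $c=c(\rho+1)$, which does not depend on $R$. Choose a smooth function $\psi\colon\R\to[0,1]$ equal to $1$ on $[c,\infty)$ and to $0$ on $(-\infty,c/2]$. For $k\in S$, set
\[
g_{k,s}(A,B)=\chi_k(kAo)\ \psi\Big(\frac{N(Bk^{-1})}{N(k^{-1})}\Big)\ \big(N(kA)N(Bk^{-1})\big)^{-s/2}.
\]
By Lemma~\ref{lem:align} and the choice of $\psi$, on the support of $g_{k,s}$ we have
\begin{equation}\label{eq:support}
N(kA)\ge cN(k),\qquad N(Bk^{-1})\ge\tfrac c2N(k^{-1}).
\end{equation}
The linear forms $A\mapsto N(kA)/N(k)$ and $B\mapsto N(Bk^{-1})/N(k^{-1})$ have uniformly bounded norms. So Lemma~\ref{lem:cutoff} and \eqref{eq:length} give, locally uniformly in $s$,
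\begin{equation}\label{eq:weights}
\|g_{k,s}\|_{C^r}=O\big((1+|k|)^re^{-|k|\RE s}\big).
\end{equation}
By \eqref{eq:support} and Lemma~\ref{lem:proj}, the derivatives of $\phi_k$ of any given order are bounded on the support of $g_{k,s}$, uniformly in $k$. Together with Lemma~\ref{lem:S}, this shows that
\[
T_sF=\sum_{k\in S}g_{k,s}\cdot(F\circ\phi_k),\qquad U_sF=(T_sF)\circ\iota
\]
define holomorphic families of bounded operators on $C^r(X)$, for $\RE s>\dsing$ and every $r\ge0$. Since $e(\gamma)$ vanishes unless $\gap(\gamma)<R$, the functional
\[
E_s(F)=\sum_{\gamma\in\Gamma}e(\gamma)w_s(\gamma)F(x_\gamma)
\]
on $C^0(X)$ is holomorphic in the same half-plane.

\begin{lem}\label{lem:equation}
For $\RE s>\delta$, we have $\Pc_s\circ(1-U_s)=E_s$.
\end{lem}

\begin{proof}
Insert \eqref{eq:partition} in the definition of $\Pc_s(F)$. In the term indexed by $k\in S$, write $\gamma=kh$. All sums converge absolutely, and we obtain
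\[
\Pc_s(F)=E_s(F)+\sum_{k\in S}\sum_{h\in\Gamma}\chi_k(kho)\,w_s(kh)\,F(\phi_kx_h).
\]
If $x_h=(A,B)$, then $w_s(kh)=w_s(h)\,(N(kA)N(Bk^{-1}))^{-s/2}$. If $\chi_k(kho)\ne0$, then Lemma~\ref{lem:product} gives $N(Bk^{-1})\ge cN(k^{-1})$, so the factor $\psi$ in $g_{k,s}(x_h)$ equals $1$. The double sum is therefore $\Pc_s(T_sF)$. This equals $\Pc_s(U_sF)$, because $w_s(h^{-1})=w_s(h)$ and $x_{h^{-1}}=\iota x_h$.
\end{proof}

\subsection{The essential spectrum}\label{sub:spectrum}

The operator $U_s^2$ is given by
\[
U_s^2F=\sum_{k,j\in S}g_{k,j,s}\cdot(F\circ\phi_{k,j}),
\]
where
\[
g_{k,j,s}=(g_{j,s}\circ\iota)\,(g_{k,s}\circ\iota\phi_j\iota),\qquad
\phi_{k,j}(A,B)=([kAj^{-1}],[jBk^{-1}]).
\]
Applying \eqref{eq:support} twice, on the support of $g_{k,j,s}$ we have
\[
N(kAj^{-1})\ge\tfrac{c^2}2N(k)N(j^{-1}),\qquad N(jBk^{-1})\ge\tfrac{c^2}2N(j)N(k^{-1}).
\]
Give $\End(V)$ the Hilbert--Schmidt norm. The singular values of the linear map $A\mapsto kAj^{-1}$ are then the products $\sigma_a(k)\sigma_{a'}(j^{-1})$. Its first gap is thus $\min\{\alpha(k),\alpha(j^{-1})\}\ge R$. The same holds for $B\mapsto jBk^{-1}$. By Lemma~\ref{lem:proj}, we have $\|D\phi_{k,j}\|\le C'e^{-R}$ on the support of $g_{k,j,s}$, with $C'$ independent of $R$.

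{\bf We now fix $R$} so large that $C'e^{-R}\le\frac12$ and
\begin{equation}\label{eq:large}
\tfrac{c^2}{2}N(k)N(k^{-1})\ge2\qquad\text{for all }k\in G.
\end{equation}
The second requirement can be met because $\|k\|\,\|k^{-1}\|\ge e^R$ on $G$.

\begin{prop}\label{prop:fredholm}
For each real $\sigma>\dsing$ there is $r$ such that $(1-U_s)^{-1}$ is a meromorphic family of bounded operators on $C^r(X)$ for $\RE s>\sigma$.
\end{prop}

\begin{proof}
Let $\Sigma=\sum_{k\in S}\|g_{k,\sigma}\|_\infty$, which is finite. By \eqref{eq:support} and \eqref{eq:large}, we have $|g_{k,s}|\le g_{k,\sigma}$ when $\RE s\ge\sigma$.

Differentiate $r$ times the formula for $U_s^2F$. The only terms containing $D^rF$ are
\[
g_{k,j,s}\cdot(D^rF\circ\phi_{k,j})(D\phi_{k,j},\dots,D\phi_{k,j}).
\]
The other terms are summable by \eqref{eq:weights}. With $\|F\|_{C^r}=\sum_{i\le r}\sup\|D^iF\|$, we obtain
\[
\|U_s^2F\|_{C^r}\le2^{-r}\Sigma^2\,\|F\|_{C^r}+C_{r,s}\|F\|_{C^{r-1}}.
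\]
The operator $U_s$ is also bounded on $C^{r-1}(X)$. The inclusion $C^r(X)\subset C^{r-1}(X)$ is compact, since $X$ is a convex body. Under these conditions, Hennion's theorem \cite{Hen} bounds the essential spectral radius of $U_s^2$ on $C^r(X)$ by $2^{-r}\Sigma^2$.

Choose $r$ with $2^{-r}\Sigma^2<1$. Then $1-U_s$ is Fredholm for all $\RE s>\sigma$. For real $s\ge1$, we have
\[
\|g_{k,s}\|_{C^r}\le C_r'\,s^r(1+|k|)^r\big(\tfrac{c^2}2N(k)N(k^{-1})\big)^{-s/2}.
\]
By \eqref{eq:large}, the norm of $U_s$ therefore tends to $0$ as $s\to+\infty$. So $1-U_s$ is invertible for some $s$, and the analytic Fredholm theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:equation} and Proposition~\ref{prop:fredholm}, the formula
\[
\Pc_s=E_s\circ(1-U_s)^{-1}
\]
gives the continuation in (i).

Suppose that $F$ vanishes near $X_1$. A sequence $x_{\gamma_i}$ with $\gap(\gamma_i)\to\infty$ accumulates only on $X_1$. So $\gap$ is bounded on $\{\gamma\mid F(x_\gamma)\ne0\}$, and the series $\Pc_s(F)$ converges for $\RE s>\dsing$. This proves (ii).

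For (iii), note that the closure of $\{x_\gamma\mid\gamma\in\Gamma_{R_0}\}$ is disjoint from $X_1$. Take $F\ge0$ equal to $1$ on this closure and vanishing near $X_1$. By Lemma~\ref{lem:attained}, the Dirichlet series $\Pc_s(F)$ has abscissa of convergence exactly $\dsing$. Its coefficients are non-negative, so it is singular at $\dsing$ by Landau's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}(i)]
The first series is $\Pc_s(F_s)$ with
\[
F_s(A,B)=\varphi(Av,Bv')\big(\xi(Av)\xi'(Bv')\big)^{-s/2}.
\]
The second is $\Pc_s(F_s)$ with $F_s(A,B)=(\|A\|_2\|B\|_2)^{-s/2}$. In both cases $s\mapsto F_s$ is entire with values in each $C^r(X)$.
\end{proof}

\section{Primitive closed geodesics}\label{sec:geod}

We prove Corollary~\ref{cor:B}(ii). As in \cite{BZ}, we first unfold the closed geodesics to axes in $\Omega$. We then observe that the contribution of an axis is a smooth function of $x_\gamma$.

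Choose $\chi\in C_c^\infty(\Omega)$ such that $\sum_{g\in\Gamma}\chi(gx)=f(x)$ for $x\in\Cc$, where $f$ is lifted to $\Omega$. Let $\gamma\in\Gamma$ be biproximal, with attracting and repelling points $\gamma^\pm\in\partial\Omega$, and suppose that its axis $(\gamma^-,\gamma^+)$ meets $\Omega$. Since $\gamma^{\pm m}o\to\gamma^\pm$, the axis lies in $\Cc$. The element $\gamma$ translates along it by
\[
\ell(\gamma)=\tfrac12\log\big(\lambda(\gamma)\lambda(\gamma^{-1})\big),
\]
where $\lambda$ is the spectral radius. Let $I(\gamma)$ be the integral of $\chi$ along the axis, with respect to Hilbert length. For all other $\gamma\in\Gamma$, put $I(\gamma)=0$.

Since $\Gamma$ is torsion-free, the stabilizer of an oriented axis is infinite cyclic, and it is the centralizer of each of its non-trivial elements. So the pairs $(c,m)\in\Gc\times\Z_{>0}$ correspond bijectively to the conjugacy classes of biproximal elements whose axis meets $\Omega$. The sum of $I$ over the class of $(c,m)$ is $\int_cf$. The function $I$ is bounded, and
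\begin{equation}\label{eq:axis}
\ell(\gamma)=|\gamma|+O(1)\qquad\text{when the axis of $\gamma$ meets $\supp\chi$.}
\end{equation}
Hence, with absolute convergence for $\RE s>\delta$,
\[
\eta_f(s)=\sum_{\gamma\in\Gamma}I(\gamma)e^{-s\ell(\gamma)} .
\]

Let $\mathcal U\subset X$ be the relatively open set of pairs $(A,B)$ such that $A$ and $B$ each have a simple dominant eigenvalue, and the dominant eigenvectors $A^+,B^+\in\overline\Omega$ lie outside $\supp\chi$. On $\mathcal U$, define
\[
F^0_s(A,B)=\big(\lambda(A)\lambda(B)\big)^{-s/2}\int_\R\chi\Big(\frac{e^tA^++e^{-t}B^+}{e^t+e^{-t}}\Big)\,dt .
\]
This function is smooth. Indeed, a simple eigenvalue and its eigenvector depend smoothly on the matrix, and the integrand is compactly supported in $t$, locally uniformly on $\mathcal U$. On an axis, $t$ is Hilbert arclength. Therefore
\[
w_s(\gamma)F^0_s(x_\gamma)=I(\gamma)e^{-s\ell(\gamma)}\qquad\text{whenever }x_\gamma\in\mathcal U .
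\]

Let $Z\subset X$ be the compact set of limits of sequences $x_{\gamma_i}$ with $I(\gamma_i)\ne0$ and $\gap(\gamma_i)\to\infty$. Let $(A,B)\in Z$. Both matrices have rank one, and $\lambda(A)\lambda(B)>0$ by \eqref{eq:length} and \eqref{eq:axis}. So each has a simple dominant eigenvalue. The corresponding eigenvectors are limits of the points $\gamma_i^\pm$, so they lie in $\partial\Omega$. Thus $Z\subset\mathcal U$.

Choose a smooth function $\kappa$, compactly supported in $\mathcal U$ and equal to $1$ near $Z$. Then
\[
\eta_f(s)=\Pc_s(\kappa F_s^0)+\sum_{\gamma\in\Gamma}(1-\kappa(x_\gamma))\,I(\gamma)e^{-s\ell(\gamma)} .
\]
The first term is meromorphic for $\RE s>\dsing$, with poles only at resonances, by Theorem~\ref{thm:A}. By the definition of $Z$, the non-zero terms of the last sum have bounded gap. By \eqref{eq:axis}, this sum is therefore holomorphic for $\RE s>\dsing$. \qed

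\section{Relatively hyperbolic subgroups}\label{sec:rel}

In this section $\Gamma$ is convex cocompact, and $\Cc$ is the convex hull of its full orbital limit set. The group $\Gamma$ is hyperbolic relative to infinite subgroups $P_1,\dots,P_m$. We write $Y_j\subset\Cc$ for the convex hull of the full orbital limit set of $P_j$, and $\di Y=\overline Y\cap\partial\Omega$ for $Y\subset\Omega$. We use the following facts from the work of Islam and Zimmer \cite[\S1.1]{IZ3}.
\begin{enumerate}[(a)]
\item Any open face of $\overline\Omega$ which meets $\di\Cc$ is contained in $\di\Cc$.
\item The group $P_j$ is the stabilizer of $Y_j$, and it acts cocompactly on $Y_j$.
\item Two translates $\gamma Y_i$ and $\gamma'Y_j$ are equal or have disjoint ideal boundaries.
\item Every non-trivial segment in $\di\Cc$ lies in some $\di(\gamma Y_j)$.
\end{enumerate}
By (c) and (d), a convex subset of $\di\Cc$ which meets $\di Y_j$ is contained in it. In particular:
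\begin{equation}\label{eq:star}
\parbox{0.85\textwidth}{if a linear subspace $H$ misses $C$ and contains a point of $\di Y_j$, then $\mathbf P(H)\cap\di\Cc\subset\di Y_j$.}
\end{equation}

\subsection{Removing a peripheral factor}

Consider the Dirichlet domain
\[
D_j=\{y\in\Cc\mid d(y,o)\le d(y,po)\text{ for all }p\in P_j\}.
\]

\begin{lem}\label{lem:dirichlet}
The closure of $D_j$ is disjoint from $\di Y_j$.
\end{lem}

\begin{proof}
By the triangle inequality, $D_j$ is star-shaped about $o$. If its closure contained a point $y\in\di Y_j$, then $D_j$ would contain the ray $[o,y)$. By \eqref{eq:fellow} and (b), this ray stays at bounded distance from $P_jo$. But on $D_j$ the distance to $P_jo$ is the distance to $o$, which is unbounded along the ray.
\end{proof}

\begin{lem}\label{lem:peel}
There are $\Delta<\infty$ and $\theta<1$ with the following property. Suppose that $|\gamma_i|\to\infty$ and $x_{\gamma_i}\to(A,B)$, with $\rank A\ge2$. After passing to a subsequence, there are $f\in\Gamma$, an index $j$, and factorizations
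\[
\gamma_i=fp_i\gamma_i',\qquad p_i\in P_j,\qquad|p_i|\to\infty,\qquad|\gamma_i|=|p_i|+|\gamma_i'|+O(1),
\]
for which one of the following holds.
\begin{enumerate}[(1)]
\item The sequence $\gamma_i'$ is constant.
\item We have $|\gamma_i'|\to\infty$ and $x_{\gamma_i'}\to(A',B')$, with $\rank A'\ge2$. The set $A(\Omega)$ has diameter at most $\Delta$, and $d(Ao,Ay)\le\theta\,d(A'o,A'y)$ for all $y\in\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:limits}, the point $Ao$ lies in a non-trivial segment of $\di\Cc$. So $Ao\in\di(fY_j)$ for some $f$ and $j$. Write $f^{-1}\gamma_i=p_i\gamma'_i$ with $p_i\in P_j$ and $\gamma_i'o\in D_j$. By Lemma~\ref{lem:dirichlet}, $|p_i|\to\infty$.

If $\gamma_i'$ has a bounded subsequence, we are in case (1). Otherwise we may assume that $x_{p_i}\to(Q,Q^-)$ and $x_{\gamma_i'}\to(A',B')$. Then $Q^-o\in\di Y_j$. The point $A'o$ lies in $\di D_j$, and hence outside $\di Y_j$.

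\emph{Lengths add.} The kernel of $Q$ contains $Q^-o$, so \eqref{eq:star} gives $QA'o\ne0$. The kernel of $B'$ contains $A'o$, so \eqref{eq:star} gives $B'Q^-o\ne0$. Therefore
\[
N(p_i\gamma_i')\asymp N(p_i)N(\gamma_i'),\qquad N\big((p_i\gamma_i')^{-1}\big)\asymp N(p_i^{-1})N(\gamma_i'^{-1}).
\]
By \eqref{eq:length}, this gives the assertion on lengths. It also shows that $A$ is a positive multiple of $fQA'$. So $\rank A'\ge2$.

\emph{Contraction.} Consider the compact sets
\begin{align*}
K_j&=\{y\in\di\Cc\mid[x,y]\subset\partial\Omega\text{ for some }x\in\di D_j\},\\
H_j&=\{\xi\in\overline{C^*}\mid\xi(o)=1,\text{ and }\xi\text{ vanishes at some point of }\di Y_j\}.
\end{align*}
By (c), (d) and Lemma~\ref{lem:dirichlet}, $K_j$ is disjoint from $\di Y_j$. By \eqref{eq:star}, every $\xi\in H_j$ is then positive on $K_j$. By compactness there is $L>1$, valid for all $j$, such that $\xi(q)\le L\,\xi(q')$ for $\xi\in H_j$ and $q,q'\in K_j$.

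For any $\xi\in\overline{C^*}$, the form $\xi\circ Q$ vanishes at $Q^-o$, so it is a non-negative multiple of an element of $H_j$. Hence $Qq\le L\,Qq'$ for $q,q'\in K_j$, and $Q(K_j)$ has diameter at most $\Delta=\log L$.

The open face $\mathcal F$ of $A'o$ contains $A'(\Omega)$, and it lies in $K_j$ by (a). By Birkhoff's theorem \cite{Bi}, a linear map between cones whose image has Hilbert diameter at most $\Delta$ contracts the Hilbert metric by a factor $\theta<1$ depending only on $\Delta$. Apply this to $Q$ on the cone over $\mathcal F$. Since $f$ preserves $d$, we obtain (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(ii)]
Fix $R$, and let $(\gamma_i)$ be a sequence in $\Gamma_R$ with $|\gamma_i|\to\infty$. After extraction, $x_{\gamma_i}\to(A,B)$ with $\rank A\ge2$. Apply Lemma~\ref{lem:peel}. In case (2), apply it again to $(\gamma_i')$, and so on.

If case (2) occurs $l$ times in a row, then $d(Ao,Ay)\le\theta^ld(o,y)$ for all $y\in\Omega$. Since $\rank A\ge2$, the left side is positive for some $y$. So the process stops. Along a subsequence, we therefore have
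\begin{equation}\label{eq:form}
\gamma_i=f_1p_{1,i}\cdots f_lp_{l,i}f_{l+1},\qquad|\gamma_i|\ge\sum_{a=1}^l|p_{a,i}|-L,
\end{equation}
where $l$, $L$ and the $f_a$ are fixed, and each $p_{a,i}$ lies in some $P_j$. A bounded sequence also has such a subsequence, with $l=0$.

It follows that there is an integer $n_0$ such that every element of $\Gamma_R$ has the form \eqref{eq:form} with $l$, $L$ and all $|f_a|$ at most $n_0$. Otherwise, choosing a counterexample for each $n_0$ would give a sequence with no such subsequence. Hence, for $s>0$,
\[
\sum_{\gamma\in\Gamma_R}e^{-s|\gamma|}\le C_{R,s}\Big(1+\sum_j\sum_{p\in P_j}e^{-s|p|}\Big)^{n_0},
\]
and $\dsing\le\max_j\delta(P_j)$.

By (b), each $P_j$ is finitely generated and its orbit map is a quasi-isometric embedding. So $\delta(P_j)=0$ if $P_j$ is virtually abelian.
\end{proof}

\subsection{The natural boundary: proof of Theorem~\ref{thm:D}}

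Let $P=P_1$, and lift the vertices to $e_0,e_1,e_2\in\overline C$. Write $pe_a=e^{\omega_a(p)}e_a$ for $p\in P$, and put
\[
\tau=\omega_0-\omega_1,\qquad u=\tfrac12(\omega_0-\omega_2).
\]
Since $P\simeq\Z^2$ acts properly on the triangle, $(\tau,u)$ identifies $P$ with a lattice of $\R^2$. By hypothesis, $\tau$ is injective on $P$. Since $e_0+e_1+e_2\in C$, we have
\[
N(p)\asymp e^{\max_a\omega_a(p)},\qquad N(p^{-1})\asymp e^{-\min_a\omega_a(p)} .
\]

Choose linear forms $e_a^*$ with $e_a^*(e_a)=1$. Consider the functions on $X$ given by
\[
a_0=e_0^*(Ae_0),\qquad a_1=e_1^*(Ae_1),\qquad b_2=e_2^*(Be_2).
\]
Let $Z\subset X$ be the compact set of limits of $x_p$ as $u(p)\to+\infty$ with $|\tau(p)|\le1$. It is non-empty. For $(A,B)\in Z$, the numbers $a_0,a_1,b_2$ are positive, and
\[
Ae_0=a_0e_0,\qquad Ae_1=a_1e_1,\qquad Ae_2=0 .
\]
In particular $\rank A\ge2$. So some $\Gamma_R$ is infinite, and $\dsing=0$ by Theorem~\ref{thm:C}(ii).

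\emph{Step 1: some neighbourhood of $Z$ contains no $x_\gamma$ with $\gamma\notin P$.} Otherwise there are $\gamma_i\notin P$ with $x_{\gamma_i}\to(A,B)\in Z$. The set $A(\Omega)$ contains the open segment $(e_0,e_1)$. The intersection of $\overline\Omega$ with the line through $e_0$ and $e_1$ is invariant under elements with $\tau\ne0$, so it equals $[e_0,e_1]$. Thus $A(\Omega)$ has infinite diameter.

We are therefore in case (1) of Lemma~\ref{lem:peel}: along a subsequence, $\gamma_i=fp_ig$ with $p_i\in P_j$. Then $Ao\in\di(fY_j)$ and $Bo\in\di(g^{-1}Y_j)$. Both points also lie in $\di Y_1$, by the definition of $Z$. By (c), $fY_j=Y_1=g^{-1}Y_j$. So $\gamma_i$ preserves $Y_1$, and $\gamma_i\in P$ by (b). This is a contradiction.

\emph{Step 2: reduction to a lattice sum.} Choose $\kappa\in C^\infty(X)$ equal to $1$ near $Z$. We take it supported in a neighbourhood as in Step 1, on which $a_0,a_1,b_2$ are bounded below by a positive constant. For $\varphi\in C_c^\infty((-1,1))$, set
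\[
F_s=\kappa\cdot\varphi\big(\log(a_0/a_1)\big)\,(a_0b_2)^{-s/2}.
\]
This is an entire family in each $C^r(X)$. For $p\in P$ we have
\[
w_s(p)F_s(x_p)=\kappa(x_p)\varphi(\tau(p))e^{-su(p)}.
\]
The lower bound on $b_2$ shows that $u(p)$ is bounded below when $\kappa(x_p)\ne0$. Also $\kappa(x_p)=1$ when $|\tau(p)|\le1$ and $u(p)$ is large. Let $h$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then $\Pc_s(F_s)$ differs by a finite sum of exponentials from
\[
H(s)=\sum_{p\in P}\varphi(\tau(p))\,h(u(p))\,e^{-su(p)} .
\]
It suffices to find $\varphi$ for which $H$ is unbounded near a dense set of points of the imaginary axis.

\emph{Step 3: Poisson summation.} Let $v$ be the covolume of $P$ in $\R^2$. Let $P^*$ be the lattice of pairs $(\xi,t)$ such that $\xi\tau+tu$ takes values in $2\pi\Z$ on $P$. For $\RE s>0$,
\[
H(s)=\frac1v\sum_{(\xi,t)\in P^*}\widehat\varphi(\xi)\,J(s+it),\qquad
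J(z)=\frac1z\int_0^1h'(u)e^{-zu}\,du ,
\]
where $\widehat\varphi(\xi)=\int\varphi(\tau)e^{-i\xi\tau}d\tau$.

For $0<\sigma\le1$ we have $\sigma J(\sigma+it)=O((1+|t|)^{-2})$. As $\sigma\to0$, this quantity tends to $1$ if $t=0$, and to $0$ otherwise.

The subgroup $\tau(P)$ is dense in $\R$, so $P^*$ has no non-zero element with $t=0$. Thus the coordinate $t$ is injective on $P^*$, and its image is dense. By dominated convergence, for every $(\xi,t)\in P^*$,
\[
\sigma H(\sigma-it)\xrightarrow[\sigma\to0^+]{}\frac{\widehat\varphi(\xi)}{v}.
\]
Take $\varphi$ with non-zero integral. Its Fourier transform is entire, so it has only countably many zeros. After replacing $\varphi(\tau)$ by $\varphi(\lambda\tau)$, with $\lambda\in[1,2]$ outside a countable set, we have $\widehat\varphi(\xi)\ne0$ for all $(\xi,t)\in P^*$. Then $H$ is unbounded near each of the points $-it$. These points are dense in the imaginary axis, which completes the proof. \qed

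\begin{thebibliography}{DMS2}

\bibitem[Be]{Be} Y. Benoist, \emph{Convexes divisibles IV: structure du bord en dimension 3}, Invent. Math. 164 (2006).

\bibitem[Bi]{Bi} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).

\bibitem[Bl]{Bl} P.-L. Blayac, \emph{Patterson--Sullivan densities in convex projective geometry}, arXiv:2106.08089.

\bibitem[BV]{BV} P.-L. Blayac and G. Viaggi, \emph{Divisible convex sets with properly embedded cones}, arXiv:2302.07177.

\bibitem[BZ]{BZ} P.-L. Blayac and F. Zhu, \emph{Ergodicity and equidistribution in Hilbert geometry}, arXiv:2106.08079.

\bibitem[DGK]{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompact actions in real projective geometry}, arXiv:1704.08711.

\bibitem[DR]{DR} N.\,V. Dang and G. Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, Duke Math. J. 173 (2024).

\bibitem[DMS1]{DMS1} B. Delarue, D. Monclair and A. Sanders, \emph{Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing}, arXiv:2403.14257.

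\bibitem[DMS2]{DMS2} B. Delarue, D. Monclair and A. Sanders, \emph{Locally homogeneous Axiom A flows II: geometric structures for Anosov subgroups}, arXiv:2502.20195.

\bibitem[DG]{DG} S. Dyatlov and C. Guillarmou, \emph{Afterword: dynamical zeta functions for Axiom A flows}, Bull. Amer. Math. Soc. 55 (2018).

\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[GLP]{GLP} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013).

\bibitem[GLW]{GLW} Y. Guedes Bonthonneau, T. Lefeuvre and T. Weich, \emph{The spectrum of Anosov representations}, arXiv:2603.24519.

\bibitem[Hec]{Hec} E. Hecke, \emph{\"Uber analytische Funktionen und die Verteilung von Zahlen mod.\ eins}, Abh. Math. Sem. Univ. Hamburg 1 (1922).

\bibitem[Hen]{Hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

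\bibitem[Is]{Is} M. Islam, \emph{Rank one Hilbert geometries}, arXiv:1912.13013.

\bibitem[IW]{IW} M. Islam and T. Weisman, \emph{Morse properties in convex projective geometry}, arXiv:2405.03269.

\bibitem[IZ1]{IZ1} M. Islam and A. Zimmer, \emph{A flat torus theorem for convex co-compact actions of projective linear groups}, J. Lond. Math. Soc. 103 (2021).

\bibitem[IZ2]{IZ2} M. Islam and A. Zimmer, \emph{Convex cocompact actions of relatively hyperbolic groups}, Geom. Topol. 27 (2023).

\bibitem[IZ3]{IZ3} M. Islam and A. Zimmer, \emph{The structure of relatively hyperbolic groups in convex real projective geometry}, arXiv:2203.16596.

\bibitem[PS]{PS} M. Pollicott and R. Sharp, \emph{Zeta functions in higher Teichm\"uller theory}, Math. Z. 306 (2024).

\bibitem[Ru76]{Ru76} D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. 34 (1976).

\bibitem[Ru90]{Ru90} D. Ruelle, \emph{An extension of the theory of Fredholm determinants}, Publ. Math. IH\'ES 72 (1990).

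\bibitem[Su]{Su} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II: structural stability implies hyperbolicity for Kleinian groups}, Acta Math. 155 (1985).

\bibitem[We]{We} T. Weisman, \emph{An extended definition of Anosov representation for relatively hyperbolic groups}, arXiv:2205.07183.

\bibitem[Ya]{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).

\end{thebibliography}

\end{document}
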